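# Generic black hole formation for the spherically symmetric Einstein–Maxwell-charged scalar field system in anti-de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spherically symmetric Einstein–Maxwell-charged scalar field system with negative cosmological constant, conformal mass and Dirichlet boundary condition. For every coupling constant, we prove that an open and dense set of data, of arbitrary mass and charge, forms a black hole and has a complete conformal infinity. The topology is scale-critical. Thus weak cosmic censorship holds, and globally regular solutions are non-generic too. Moreover, any solution that survives $N$ reflections is within distance $C_0N^{-1/2}$ of data forming a trapped surface, where $C_0$ is a universal constant.

## 1. Introduction

### 1.1. Motivation

For a real scalar field in spherical symmetry, Christodoulou [6–8] showed that generic asymptotically flat data form no naked singularity. His argument combines a trapped surface formation criterion with a blueshift instability. An and Lim [1] proved such a criterion for the Einstein–Maxwell-charged scalar field system. An and Tan [3] then obtained weak cosmic censorship for that system, and Zheng [24] constructed charged naked singularities. In these works the cosmological constant $\Lambda$ vanishes, and waves can escape to infinity.

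When $\Lambda<0$, a reflecting boundary prevents this escape. Dafermos and Holzegel [12] conjectured that arbitrarily small perturbations of anti-de Sitter space (AdS) can form black holes, and Bizoń and Rostworowski [4] observed this numerically for a scalar field. Moschidis proved it for null dust with an inner mirror [20] and for massless Vlasov matter [21]. He has also announced, in lectures, a result for a conformally coupled scalar field. These theorems construct particular families of small data.

On the other hand, numerical work finds apparently stable time-periodic solutions [19] and many static charged solitons [14]. For large data in $2+1$ dimensions, Cicortas [10] proved weak cosmic censorship; there an open set of data never collapses.

In $3+1$ dimensions this leaves two questions. Does weak cosmic censorship hold when $\Lambda<0$? Can an open set of data avoid collapse, perhaps with the help of electric repulsion? We answer both at the scale-critical level of regularity, which is also the level of [8].

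### 1.2. The Main Result

We set $\Lambda=-3$, absorb a factor $\sqrt{4\pi}$ into $\phi$, and consider

$$
\begin{gathered}
\mathrm{Ric}_{\mu\nu}-\tfrac12Rg_{\mu\nu}-3g_{\mu\nu}=2T_{\mu\nu},\qquad D^\mu D_\mu\phi=-2\phi,\qquad \nabla^\nu F_{\nu\mu}=\mathfrak e\,\mathrm{Im}(\bar\phi D_\mu\phi),\\
T_{\mu\nu}=\mathrm{Re}(D_\mu\phi\overline{D_\nu\phi})-\tfrac12g_{\mu\nu}\big(D^\alpha\phi\overline{D_\alpha\phi}-2|\phi|^2\big)+F_{\mu\alpha}F_\nu{}^\alpha-\tfrac14g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}.
\end{gathered}\tag{1.1}
$$

Here $F=d\mathcal A$, $D=\nabla+i\mathfrak e\mathcal A$, and $\mathfrak e\in\mathbb R$ is arbitrary. We use a double null foliation:

$$
g=-\Omega^2du\,dv+r^2g_{S^2},\qquad r=\tan x,\qquad t=\tfrac{u+v}2,\qquad \rho=\tfrac{v-u}2 .
$$

The center is $\Gamma=\{\rho=0\}$ and conformal infinity is $\mathcal I=\{\rho=\pi/2\}$. The boundary condition is that $\psi:=r\phi$ vanishes on $\mathcal I$. A radial light ray leaving $\Gamma$ is reflected at $\mathcal I$ and returns after coordinate time $\pi$.

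On $t=0$ we take $x=\rho$, $\partial_tx=0$ and $\mathcal A_\rho=0$. We prescribe $(\psi,D_t\psi)=(\psi_0,\psi_1)\in C^{1,1}\times C^{0,1}$, vanishing at both ends. After odd extension, this pair is encoded by

$$A_0=\psi_0'+\psi_1,$$

a Lipschitz function of mean zero on $\mathbb T=\mathbb R/\pi\mathbb Z$. Let $\mathfrak D$ be the set of such $A_0$ for which the initial slice has no minimal sphere. In the notation of Section 2, this means $h>0$. We give $\mathfrak D$ the scale-invariant norm

$$\|A_0\|=\|A_0\|_{L^\infty}+\|A_0\|_{\dot H^{1/2}} .$$

The second term is the critical Sobolev norm of $(\psi_0,\psi_1)$ in $\dot H^{3/2}\times\dot H^{1/2}$.

Each datum has a maximal development (Proposition 2.1). We use the following terms.

- The datum *forms a black hole* if some point of its development is not in the past of $\mathcal I$.
- $\mathcal I$ is *complete* if it has infinite duration in the metric $r^{-2}g$.
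- The datum is *untrapped up to time $T$* if its development contains $\{t\le T\}$ and $\partial_vx>0$ there.
- $\mathfrak C\subset\mathfrak D$ is the interior of the set of data whose development contains a trapped sphere.

**Theorem 1.1 (Main Theorem).** *Let $\mathfrak e\in\mathbb R$. There is an open and dense subset of $\mathfrak D$ all of whose elements form a black hole and have complete $\mathcal I$. Every datum that does not form a black hole lies on the boundary of $\mathfrak C$.*

A development without a black hole either exists for all time or ends in a singularity on $\Gamma$. The next two theorems address these cases.

**Theorem 1.2.** *There is a universal constant $C_0$ with the following property. If $A_0\in\mathfrak D$ is untrapped up to time $N\pi$, where $N\ge1$ is an integer, then there is $\tilde A_0\in\mathfrak C$ with*

$$\tilde A_0-A_0\in C^\infty,\qquad \|\tilde A_0-A_0\|+\|\tilde A_0-A_0\|_{BV}\le C_0N^{-1/2},$$

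*whose development has a trapped sphere in $\{t<N\pi\}$.*

The *blueshift* at the center is $B(t)=1/\Omega|_{\rho=0}$.

**Theorem 1.3.** *Let $z\in\Gamma$ have time $T>0$. Suppose that the causal past of $z$, with $z$ removed, lies in the development and has $\partial_vx>0$. If $B$ is bounded on $[0,T)$, then $z$ lies in the development.*

**Remark 1.** For $A_0=0$, Theorem 1.2 gives the instability of AdS: some data of size $\varepsilon$ collapse after $O(\varepsilon^{-2})$ reflections, the scaling seen in [4]. The same bound holds around every regular soliton or time-periodic solution. Our perturbations are real, so the results also hold for a real uncharged field.

**Remark 2.** Cauchy stability holds in our norm (Corollary 3.6). The collapse in Theorem 1.2 is therefore a long-time effect.

**Remark 3.** We make no claim about smoother topologies, where the islands of stability of [19] may persist. The stability of naked singularities is known to depend on regularity [23]. We treat only the conformal mass. We also do not claim that every black hole in the open dense set contains a trapped sphere; compare the extremal black holes of [17].

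**Remark 4.** For $\Lambda=0$, a breakdown criterion in terms of the blueshift appears in [3]; see also [7, 8]. Our proof of Theorem 1.3 does not use these results.

## 2. Preliminaries and Set-up

Put $\omega=\sin x\cos x$ and $\sigma=\cos^3x/\sin x$. Define $p,q,\kappa,h$, the renormalized Hawking mass $m$, the charge $Q$, and $\theta,\zeta$ by

$$
\begin{gathered}
p=\partial_vx,\qquad q=-\partial_ux,\qquad \Omega^2=\frac{4\kappa q}{\cos^2x},\qquad h=\frac p\kappa=1-2m\sigma,\\
F_{uv}=\frac{2Q\kappa q}{\sin^2x},\qquad \theta=rD_v\phi,\qquad \zeta=-rD_u\phi .
\end{gathered}
$$

We abbreviate

$$
U=\frac{Q^2}{\sin^2x}-\frac{2|\psi|^2}{\cos^2x},\qquad W=2m\cot^2x\,(1+2\sin^2x)-\sigma U,\qquad G=\frac2{\cos^2x}+\frac{i\mathfrak eQ}{\sin^2x}.
$$

Then (1.1) reduces to the following system (compare [3, 16, 18]):

$$\partial_up=-\partial_vq=-W\kappa q,\tag{2.1}$$

$$\partial_u\kappa=-\frac{\sigma\kappa|\zeta|^2}{q},\qquad \partial_v\Big(\frac hq\Big)=-\frac{\sigma|\theta|^2}{\kappa q},\tag{2.2}$$

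$$\partial_vm=\frac{|\theta|^2}{2\kappa}+\frac{pU}2,\qquad \partial_um=-\frac{h|\zeta|^2}{2q}-\frac{qU}2,\tag{2.3}$$

$$\partial_vQ=-\mathfrak e\,\mathrm{Im}(\bar\psi\theta),\qquad \partial_uQ=-\mathfrak e\,\mathrm{Im}(\bar\psi\zeta),\tag{2.4}$$

$$D_u\theta=\frac{p\zeta}\omega+\kappa qG\psi,\qquad D_v\zeta=-\frac{q\theta}\omega-\kappa q\bar G\psi.\tag{2.5}$$

Solutions are required to have $x,\psi\in C^{1,1}_{\rm loc}$ and $\kappa,q>0$, with $x=\psi=m=Q=0$ on $\Gamma$, and $x=\pi/2$, $\psi=0$ on $\mathcal I$. At both ends $h=1$ and $p=q=\kappa$. On $\mathcal I$, both $Q$ and $m=m_\infty$ are constant, and the boundary time is $\int2p\,dt$.

A sphere is trapped when $h<0$. By (2.2), $h>0$ on every outgoing cone that reaches $\mathcal I$.

Where $h>0$, we set

$$
\begin{gathered}
a=\frac\theta p,\quad b=\frac\zeta q,\quad \Phi=\frac\psi\omega,\quad \alpha=a+\Phi=\frac{D_v\psi}p,\quad \beta=b+\Phi=-\frac{D_u\psi}q,\\
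w=\frac Wh,\qquad Z=\frac1h\Big(4m\cot x+\frac{i\mathfrak eQ}{\sin^2x}\Big).
\end{gathered}
$$

These satisfy

$$
\begin{aligned}
D_u\alpha&=q(wa+Z\psi),& D_v\beta&=-p(wb+\bar Z\psi),\\
D_v\Phi&=p(a/\omega+2\Phi\tan x),& D_u\Phi&=-q(b/\omega+2\Phi\tan x).
\end{aligned}\tag{2.6}
$$

**Reflected rays.** We label a reflected light ray by $s\in\mathbb T$, the value of $v$ on its incoming segments and of $u$ on its outgoing segments. At time $t$ the ray is at $\rho=\mathrm{dist}(s,t)$. Put

$$(A,P,\hat a)(t,s)=\begin{cases}(\alpha,p,a)&\text{if } s=t+\rho\ \text{(incoming)},\\ (\beta,q,b)&\text{if } s=t-\rho\ \text{(outgoing)}.\end{cases}$$

The functions $A,P$ are locally Lipschitz, with $A(0,\cdot)=A_0$ and $P(0,\cdot)=\frac12$. The other ray through the same point has label $2t-s$, and we write $P^*=P(t,2t-s)$. We also put $B(t,s)=1/(2P(t,s))$, so that $B(t)=B(t,t)$.

Unless stated otherwise, we use the gauge $\mathcal A_\rho=0$, with $V=\mathfrak e\mathcal A_t$ vanishing on $\Gamma$. Then

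$$\partial_t\log P=-K,\qquad \partial_tA=K\hat a-iVA+R.\tag{2.7}$$

Here $(K,R)=2P^*(w,Z\psi)$ on incoming segments, and $(K,R)=-2P^*(w,\bar Z\psi)$ on outgoing ones. With $J=[t-\rho,t+\rho]$ and $\Upsilon=p|a|^2+q|b|^2$, the other unknowns are recovered on each slice from

$$
\begin{gathered}
x=\int_JP,\qquad \psi=\int_JPA,\qquad \partial_\rho Q=-\mathfrak e\,\mathrm{Im}\big(\bar\psi(p\alpha-q\beta)\big),\\
\partial_\rho m+\sigma\Upsilon m=\tfrac12\Upsilon+\tfrac12(p+q)U,\qquad \partial_\rho V=-\frac{4\mathfrak eQpq}{h\sin^2x}.
\end{gathered}\tag{2.8}
$$

Thus $\psi/x$ is the $P$-weighted mean $\langle A\rangle$ of $A$ over $J$. Likewise $-\psi/(\frac\pi2-x)$ is the weighted mean over $\mathbb T\setminus J$.

The next proposition is proved in the Appendix.

**Proposition 2.1.** *Each datum has a maximal development, unique up to gauge. It is a relatively open subset of the strip $\{t\ge0,\ 0\le\rho\le\pi/2\}$ and contains the causal past of each of its points.*

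*Suppose that it contains the causal past of $z$, except possibly $z$. Then it contains $z$ if the following bounds hold in that past, near $z$.*

1. *For $z\notin\Gamma\cup\mathcal I$: $x$ stays away from $0$ and $\pi/2$, and $\phi,m,Q,\theta,\zeta,\log\kappa,\log q$ are bounded.*
2. *For $z\in\Gamma\cup\mathcal I$: $A,\log P,\log h,m,Q$ and $\hat a/\rho$ are bounded.*

We compare neighboring rays along $\mathfrak d=\partial_s+\frac12\partial_t$. This is $\partial_v$ on incoming segments and $\partial_u$ on outgoing ones. By (2.1), $\mathfrak dP^*=\pm wPP^*$ contains no derivative of $P$. We will use the elementary fact that

$$\text{if } f \text{ and } \mathfrak df \text{ are bounded, then } \textstyle\int_{t_1}^tf(t',s)\,dt' \text{ is Lipschitz in }(t,s).\tag{2.9}$$

Outside Section 3.3, the constants in $\lesssim$ and $\approx$ are universal, as is $C_0$, which may change from line to line.

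**Lemma 2.2.** *Suppose $P,1/P,1/h,|A|\le M$. Let $C$ denote constants depending on $M$ and $\mathfrak e$.*

*(a) We have*

$$|\Phi|+|\partial_sV|+|\mathfrak dR|\le C,\qquad |m|+|V|+|R|\le C\rho,\qquad |Q|+|U|\le C\rho^2.$$

*On $\{\rho\ge\eta\}$, the functions $K$, $K\Phi$ and their $\mathfrak d$-derivatives are bounded in terms of $M,\mathfrak e,\eta$.*

*(b) If $x\le\frac12$, $\frac12\le h\le2$ and $\sup_JP\le20\inf_JP$, then $|\Phi-\langle A\rangle|\le C\rho^2$ and*

$$|K|\lesssim\frac{|m|}{x\rho}+C\rho,\qquad |\mathfrak dK|\lesssim\frac{|\hat a|^2+|m|/x}{\rho^2}+C,\qquad |\mathfrak d\Phi|\lesssim\frac{|\hat a|}\rho+C\rho.$$

*Proof.* The two mean value formulas bound $\Phi$ and $\Phi-\langle A\rangle$. Then (2.8) bounds $Q,U,m,V$ in turn, since $\sigma\Upsilon\ge0$. Of these, only the bound for $V$ uses $h$.

The other bounds follow by differentiating the formulas for $K$ and $R$ with (2.1)–(2.6). Near $\Gamma$ we have $Z=O(1)$, $\mathfrak dZ=O(1/\rho)$ and $\psi=O(\rho)$. Near $\mathcal I$, the quotient $W/\omega$ is a smooth function of $(x,m,Q,\psi)$. The changes of sign at reflections create no jumps, because $R$ vanishes at both ends and $w$ vanishes on $\mathcal I$. In (b) we use $x\approx P\rho$. ∎

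## 3. Black Hole Formation for Generic Data

### 3.1. Outline

1. We show that a black hole forces $\mathcal I$ to be complete, and that a first singularity on $\Gamma$ has unbounded blueshift.
2. We add to the data a very thin pulse of amplitude $\varepsilon$ on a ray $s_0$. At its $n$-th passage through $\Gamma$ it has amplitude about $\varepsilon B_n$, where $B_n=B(s_0+n\pi)$. It keeps its shape as long as $\varepsilon^2S$ is below a universal constant, where $S=\sum_{n<N}B_n^2$. The size of the background does not enter this condition.
3. A ray just behind the pulse gains blueshift at each passage. So a perturbation of size $S^{-1/2}$ multiplies $S$ by a fixed factor greater than one. Repeating this with ever thinner pulses makes $S$ arbitrarily large, and the costs form a geometric series.
4. The Lorentzian Bonnet–Myers theorem supplies a starting ray with $S\ge N$.
5. Once one $B_n$ is much larger than its predecessors, a final pulse forms a trapped sphere.

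Using the blueshift to destabilize a singularity is Christodoulou's idea [8]. The gain of energy by the outer of two crossing shells, and the use of beams on a hierarchy of scales, come from [13, 20, 21]. The last step is a short pulse argument in the spirit of [9], and of the scale-critical criteria in [2] and [1, Theorem 1.2].

### 3.2. Extension away from the center

The arguments here adapt those of [11, 16, 18].

**Lemma 3.1.** *Let $z\notin\Gamma$. Suppose that its causal past, with $z$ removed, lies in the development and has $h\ge0$. If $z\in\mathcal I$, suppose also that the boundary time up to $z$ is finite. Then $z$ lies in the development.*

*Proof.* Write $z=(u_1,v_1)$.

*Interior points.* On a small rectangle $[u_0,u_1]\times[v_0,v_1]$, monotonicity keeps $x$ away from $0$ and $\pi/2$ and bounds $\kappa$ above. Also $h\ge0$ bounds $m$ above. On an outgoing segment let $\mathcal E=\int_{v_0}^v|\theta|^2/\kappa$. By (2.3) and Cauchy–Schwarz,

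$$\mathcal E\le C'+C\sup|\phi|^2,\qquad \sup|\phi|^2\le C'+C(v_1-v_0)\mathcal E,$$

where $C$ does not grow as $v_0\uparrow v_1$. For $v_0$ close to $v_1$ this bounds $\mathcal E$ and $\phi$, hence $Q,m,W$. Then (2.1) bounds $\log q$, the linear system (2.5) bounds $\theta,\zeta$, and (2.2) bounds $\log\kappa$. Proposition 2.1 applies.

*Boundary points.* On a cone $u<u_1$, Hardy's inequality gives

$$\int_r^\infty r^2|\phi|^2dr\le\frac49\int_x^{\pi/2}|a|^2dx .$$

Hence, by (2.3), $m\le m_\infty$ as long as $h\ge\frac{17}{18}$ between the point and $\mathcal I$. By continuity, $h\ge\frac{17}{18}$ for $x\ge x_\infty$, where $x_\infty<\pi/2$ depends only on $m_\infty$.

Let $\mathcal E=\int_{v_0}^{u+\pi}|\theta|^2/\kappa$. Since $\partial_u\kappa\le0$ and the boundary time is finite, $\int_{v_0}^{u+\pi}\kappa\,dv\le\epsilon(v_0)$, where $\epsilon(v_0)\to0$ as $v_0\uparrow v_1$. Integrating from $\mathcal I$ gives $\sup|\phi|^2\le C\epsilon(v_0)\mathcal E$. We use this for $x\le x_\infty$ and Hardy's inequality for $x\ge x_\infty$, and obtain

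$$m_\infty-m(u,v_0)\ge\big(\tfrac12-\tfrac8{17}-C\epsilon(v_0)\big)\mathcal E .$$

So $\mathcal E$ is bounded, and then so are $\psi,Q,m,W$. By (2.1), $\log q$ is bounded. Since $\kappa=q$ on $\mathcal I$, both $\kappa$ and $p$ are bounded above. Thus $x\to\pi/2$ at $z$, so $h\ge\frac{17}{18}$ near $z$. Now $w$ and $w\Phi$ are bounded, and (2.7) bounds $\log P$ and $A$. Proposition 2.1 applies. ∎

**Corollary 3.2.** *If a datum forms a black hole, then $\mathcal I$ is complete.*

*Proof.* Let $u_{\mathcal H}$ be the supremum of those $u$ whose cone reaches $\mathcal I$. By assumption it is finite, and the cone $u=u_{\mathcal H}$ starts in the development. The region $u<u_{\mathcal H}$ lies in the development and has $h>0$. By Lemma 3.1, the first point of the cone outside the development is its endpoint on $\rho=\pi/2$, and the boundary time up to that point is infinite. ∎

### 3.3. Proof of Theorem 1.3

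In this subsection, implicit constants depend on the solution. We work in $\{u_0\le u\le v\le T,\ u<T\}$, in the gauge $\mathcal A_v=0$, $\mathcal A_u|_\Gamma=0$. A prime denotes $p^{-1}\partial_v$. We write $\int^-$ for the integral along the incoming ray from $u=u_0$ to the point considered.

**Step 1: the geometry.** We have $\partial_u\kappa\le0$ and $\kappa=1/(2B)$ on $\Gamma$, so $\kappa\approx1$. By (2.2), $\int^-|b|^2dx/x\lesssim1$. Cauchy–Schwarz gives $|\phi|\lesssim1+|\log x|^{1/2}\lesssim x^{-1/8}$.

Then (2.3) gives $m\gtrsim-x^{11/4}$, so $h,p\lesssim1$ and $x\lesssim v-u$. By increasing $u_0$ we may assume that $x$ is small. Since $h>0$, we also have $\int_u^v|\theta|^2/\kappa\lesssim x$. Hence $|Q|\lesssim x^{11/8}(v-u)^{1/2}$ and $W\gtrsim-x^{-1/4}$. By (2.1), $p(u,v)\ge p(v,v)-Cx^{3/4}$. Therefore

$$p\approx h\approx1,\qquad x\approx v-u,\qquad |Q|\lesssim x^{15/8},\qquad |U|\lesssim x^{7/4},\qquad |G|+|Z|\lesssim x^{-1/8}.$$

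By (2.2), $q(u,v')\lesssim q(u,v)$ for $v'\le v$. Consequently $|\mathcal A_u|\lesssim qx^{7/8}$.

Put $\hat m=m+x^{5/2}$ and $\mu=\hat m/x\lesssim1$. Then $d\hat m/dx\approx|a|^2+x^{3/2}$ along outgoing rays, and $d\hat m/dx\approx|b|^2+x^{3/2}$ along incoming rays. Also $|w|\lesssim\mu/x\lesssim w+Cx^{1/2}$. Since $p\approx1$, (2.1) gives

$$\int^-\mu\,\frac{dx}x\lesssim1.\tag{3.1}$$

**Step 2: scale-invariant bounds.** Commuting (2.6) with $D_v$ gives

$$D_u(p^2\alpha')=p^2q\Big[w(wa+Z\psi)+w'a-w\Phi'+(Z\psi)'+\frac{2i\mathfrak eQ\alpha}{h\sin^2x}\Big].$$

By Step 1, the bracket is $\lesssim(|a|^3+\mu|a|)x^{-2}+x^{-1/4}(1+|a|^2)$. Hence

$$|\alpha'|\lesssim1+\int^-\big(|a|^3+\mu|a|\big)\frac{dx}{x^2}.\tag{3.2}$$

By (2.5), at an earlier point of the same incoming ray, with radius $\tilde x$, we have $|a(\tilde x)|\lesssim|a(x)|+1+\log^{1/2}(\tilde x/x)$. So (3.2) and (2.6) give $|a'|\lesssim(1+|a|^3)/x$.

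Thus $(1+|a|^2)^{-1}$ has derivative $O(1/x)$ along outgoing rays. It follows that

$$x\log(1+|a(x)|^2)\lesssim\int_{x/2}^x(1+|a|^2)\lesssim x.$$

So $a$ is bounded. Then $|a'|\lesssim1/x$, which together with $\int_{x/2}^x|a|^2\lesssim\mu x$ gives $|a|^3\lesssim\mu$.

The function $a_1:=(\omega a)'/\omega=\alpha'-2\alpha\tan x$ therefore satisfies (3.2), and also

$$|a_1|\lesssim1+\int^-\mu\,\frac{dx}{x^2}.\tag{3.3}$$

**Step 3: mass cannot stay near the center.** Fix a ray $v=\bar v\le T$ and parametrize it by $y=x(u,\bar v)$. We claim that there is $\varepsilon_0>0$, independent of $\bar v$, such that the following is impossible when $\varepsilon\le\varepsilon_0$ and $2y_1\le x(u_0,\bar v)$:

$$y_1\le\varepsilon^4,\qquad \mu(y_1)=\varepsilon,\qquad \mu(y)\le\varepsilon(y/y_1)^{1/4}\quad\text{for }y\ge y_1.\tag{3.4}$$

Assume (3.4). Put $m_1=\varepsilon y_1$ and $m_y=m_1(y/y_1)^{5/4}$. We regard $y$ as a function of $u$, and consider only points with $v\le\bar v$ and $y\ge y_1$.

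*Decay in $x$.* On the past incoming ray of such a point, at radius $\tilde x$, the value of $y$ is $\lesssim\tilde x+y$, because $x\approx v-u$. Since $\hat m$ increases with $v$, and $m_y\ge y^2$, (3.3) gives $|a_1|\lesssim\min(1/x,m_y/x^2)$. Integrating from $\Gamma$ gives

$$|a|\lesssim\min\big(1,(m_y/x)^{3/4}\big).$$

We insert this into (3.2). At points with $y_1\le y\le2y_1$ we obtain

$$|a_1|\lesssim\frac{\varepsilon^{7/4}}{y_1}+\int^-_{\tilde x\le2y_1}\frac{m_1|a|}{\tilde x^3}\,d\tilde x\lesssim m_1^{7/4}x^{-11/4}.\tag{3.5}$$

*Smallness of $\omega a$ on part of the ray $\bar v$.* On this ray, for $y_1\le y\le2y_1$, put

$$k=\omega a,\qquad Y=\int_0^ya\tan x\,dx-a\sin^2y=-\int_0^ya_1\sin^2x\,dx,$$

where the integrals are along outgoing cones. By (3.5), $|Y|\lesssim m_1^2\varepsilon^{-1/4}$. From (2.5),

$$\partial_u(\theta\tan x)-\partial_v(\zeta\tan x)=O(qx^{7/4}),\qquad \partial_ua=q\big(wa+b/\omega+O(x^{3/4})\big).$$

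On this part of the ray, $\mu\lesssim\varepsilon$ and $|a|\lesssim\varepsilon^{3/4}$. Hence

$$-\frac{dY}{dy}=2k+O(m_1\varepsilon^{3/4}),\qquad -\frac{dk}{dy}=b+O(\varepsilon^{3/4}).$$

Since $\int_{y_1}^{2y_1}|b|^2dy\lesssim m_1$, there is an interval $I=[y_2,y_2+\ell]\subset[y_1,2y_1]$, with $\ell=m_1\varepsilon^{-3/8}$, on which $\int_I|dk/dy|^2\lesssim\varepsilon\ell$. The oscillation of $k$ on $I$ is then $\lesssim m_1\varepsilon^{1/8}$. By the equation for $Y$, its mean obeys the same bound. Thus

$$|k|\lesssim m_1\varepsilon^{1/8}\quad\text{on }I.$$

*Propagation inward.* Let $u_2$ correspond to $y_2$. Fix a small $\lambda>0$, and define $v_0$ by $x(u_2,v_0)=\lambda m_1$. Consider the region $\{u\le u_2,\ v_0\le v\le\bar v\}$, where $x\ge\lambda m_1$. By (2.1), $q(u,\bar v)\le C_\lambda q(u,v)$ there while $y\in I$. So points of the region with $y\notin I$ have $x\ge\ell/C_\lambda$.

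Let $\Psi(x_0)$ be the supremum of $|\omega a|$ over points of the region with $y\in I$ and $x\ge x_0$. We integrate $(\omega a)'=\omega a_1$ inward from $\bar v$ and use the first inequality in (3.5). At points with $y\notin I$ we use $|a|\lesssim(m_1/x)^{3/4}$. By Fubini's theorem,

$$\Psi(x_0)\lesssim m_1\varepsilon^{1/8}+C_\lambda m_1^{7/4}\ell^{-3/4}+\int_{x_0}^{2y_1}\frac{m_1\Psi(x)}{x^2}dx .$$

Grönwall's inequality gives $\Psi(\lambda m_1)\le C_\lambda m_1\varepsilon^{1/8}$. Integrating $d\hat m/dx$ along $u=u_2$, we find

$$m_1\le\hat m(u_2,\bar v)\le C\lambda m_1+C_\lambda m_1\varepsilon^{1/4}+Cy_1^{5/2}.$$

This is false if first $\lambda$ and then $\varepsilon_0$ are small. The claim follows.

**Step 4: conclusion.** As in [8, Lemma 2], (3.1) and the monotonicity of $\hat m$ imply that $\mu\to0$ along $v=T$. So we can choose $u_1<T$ and $L\ge1$ such that

$$\mu<Lx^{1/4}\ \text{ on }[u_0,u_1]\times\{T\},\qquad Lx(u_1,T)^{1/4}<\varepsilon_0,\qquad 2x(u_1,T)<x(u_0,T).$$

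These inequalities persist on nearby rays. On such a ray, a first point with $\mu=Lx^{1/4}$ would satisfy (3.4). Hence $\mu\lesssim x^{1/4}$ throughout the region.

Now (3.3) gives $|a|\lesssim x^{1/4}$, and hence $\mu\lesssim x^{1/2}$. Two applications of (3.2) give first $|a|\lesssim x^{3/4}$, $\mu\lesssim x^{3/2}$, and then $|a|\lesssim x$. By (2.5), $|b|\lesssim x$. So $\phi$, $A$ and $\log q$ are bounded, and Proposition 2.1 applies. ∎

### 3.4. Estimates near the center

We measure critical regularity by pointwise inequalities of the type introduced by Hajłasz [15]. Write $f_I$ for the mean of $f$ over an interval $I$.

A weight $H:\mathbb T\to[0,\infty]$ is *admissible* if $((H^{3/2})_I)^{2/3}\le C_1\inf_IH$ for every interval $I$. Here $C_1$ is a fixed large universal constant. Sums and positive multiples of admissible weights are admissible. We say that $H$ *controls* $f$ on $I$ if

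$$|f(s)-f(s')|\le|s-s'|^{1/2}\big(H(s)+H(s')\big)\qquad\text{for }s,s'\in I.$$

The following facts are proved in the Appendix.

**Lemma 3.3.** *(a) Let an admissible $H$ control $f$ on $I$. For $s\in I$ and $0<\ell\le|I|/2$,*

$$
\begin{gathered}
|f(s)-f_I|\lesssim|I|^{1/2}H(s),\qquad (|f-f_I|^2)_I\lesssim|I|\inf_IH^2,\\
|f(s)-f_I|\lesssim\ell^{1/2}H(s)+\|H\|_{L^2(I)}\log(|I|/\ell).
\end{gathered}
$$

*(b) Every Lipschitz $f$ on $\mathbb T$ is controlled by an admissible $H$ with $\|H\|_{L^2}\lesssim\|f\|_{\dot H^{1/2}}$.*

The next lemma bounds the nonlinear effect of one passage through $\Gamma$.

**Lemma 3.4.** *Consider a solution with $h>0$ on $\mathcal U=\{t_1\le t\le t_2,\ \rho\le v_1-t\}$. The labels present at time $t$ form the interval $J_t=[2t-v_1,v_1]$. Assume the following.*

- *On $\mathcal U$ we have $P,1/P,|A|\le M$ and $\sup P\le20\inf P$.*
- *An admissible $H\ge\tau>0$ controls $A(t,\cdot)$ on $J_t$ for each $t$.*
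- *$E:=\int_{J_{t_1}}H^2$ is below a small universal constant.*
- *$v_1-t_1$ is small in terms of $M,\tau,\mathfrak e$.*

*Then $\frac12\le h\le2$, and at each point $(t,s)$ of $\mathcal U$,*

$$|\hat a|\lesssim\rho^{1/2}H(s),\qquad (|\hat a|^2)_J\lesssim\rho H(t)^2,\qquad |K|\lesssim\min\big(H(t)^2,E/\rho\big).\tag{3.6}$$

*Moreover, let $\chi$ be Lipschitz and $\mathcal J(t,s)=\int_{t_1}^t\chi K\hat a\,dt'$. For $s,s'\in J_t$ and $\ell=|s-s'|$,*

$$|\mathcal J(t,s)-\mathcal J(t,s')|\lesssim\sup|\chi|\;E\,\ell^{1/2}\big(H(s)+H(s')\big)+M\,\mathrm{Lip}(\chi)\,\ell.\tag{3.7}$$

*Proof.* Since $H\ge\tau$ and $\rho$ is small, the terms carrying $C$ in Lemma 2.2 are absorbed in all the estimates below.

The first bound in (3.6) follows from Lemma 3.3(a). The same lemma, with Hardy's inequality for the means $\langle A\rangle$, gives $(|\hat a|^2)_J\lesssim\rho\inf_JH^2\lesssim E$. By (2.8), $|m|/x$ obeys the same bound. This gives the bounds for $h$ and $K$. So far only a single slice has been used. We also have

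$$|\hat a|\lesssim\ell^{1/2}H(s)+E^{1/2}\log(2\rho/\ell)\qquad(\ell\le\rho).\tag{3.8}$$

For (3.7), let $s'=s+\ell$. We pair the point $z=(t',s)$ with $z'=(t'+\ell/2,s')$.

Where $\rho\le3\ell$, (3.6) gives $|K\hat a|\lesssim H(t')^2\ell^{1/2}H(s)$, and likewise on the ray $s'$. These points contribute an acceptable amount. Two end intervals, of length at most $\ell/2$, are left unpaired. On their part with $\rho\ge3\ell$ we have $|K\hat a|\lesssim E\ell^{-1/2}(H(s)+H(s'))$, which is also acceptable.

It remains to treat pairs with $\rho=\rho(z)\ge2\ell$. The segment $zz'$ is an integral curve of $\mathfrak d$ in $\mathcal U$, on which the distance to $\Gamma$ is comparable to $\rho$. Lemma 2.2(b) and (3.8) give

$$|K(z')-K(z)|\lesssim E\,\ell\rho^{-2}\log^2(\rho/\ell).$$

Similarly $|\Phi(z')-\Phi(z)|\lesssim\ell\rho^{-1/2}H(s)$, by admissibility. Using the control of $A(t',\cdot)$, and then (2.7) along the ray $s'$, we get

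$$|A(z')-A(z)|\lesssim\ell^{1/2}(H(s)+H(s')).$$

Therefore

$$|K\hat a(z')-K\hat a(z)|\lesssim\Big(E\,\frac{\ell^{1/2}}{\rho^{3/2}}\log^2\frac\rho\ell+H(t')^2\Big)\ell^{1/2}\big(H(s)+H(s')\big).$$

The first factor has integral $\lesssim E$ over $\{\rho\ge2\ell\}$. Finally, the variation of $\chi$ contributes $\lesssim\mathrm{Lip}(\chi)\,\ell\int|K\hat a|\lesssim M\,\mathrm{Lip}(\chi)\,\ell$. ∎

### 3.5. Estimates for perturbations

Tildes refer to the perturbed solution, and $\Delta f=\tilde f-f$. We put $B(t)=1$ for $t<0$.

**Proposition 3.5.** *There is a universal $c_0>0$ with the following property. Let $A_0$ be untrapped up to time $T+\gamma$, with $\gamma>0$. Fix $c\in(0,c_0]$ and $\tau>0$. Let $\Delta A_0$ be Lipschitz with mean zero and $|\Delta A_0|\le1$. Suppose that it is controlled by an admissible $H\ge\tau$ with*

$$\int_{-\gamma}^{T+\gamma}B(t)^2H(t)^2dt\le c.$$

*If $\|\Delta A_0\|_{L^2}$ is small enough, depending on $A_0,T,\gamma,c,\tau$, then $\tilde A_0$ belongs to $\mathfrak D$ and is untrapped up to time $T$. Moreover, the following hold for $t\le T$, where $o(1)\to0$ as $\|\Delta A_0\|_{L^2}\to0$.*

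*(i) $|\Delta\log P|\lesssim c$ and $|\Delta A|\le C_*\|\Delta A_0\|_{L^\infty}+o(1)$. The constant $C_*$ depends only on upper bounds for $T$ and for the unperturbed solution.*

*(ii) For each $\rho_0>0$, we have $\sup_{\rho\ge\rho_0}|\Delta h|+\sup_s\int_{\{\rho\ge\rho_0\}}|\Delta K|\,dt=o(1)$.*

*(iii) There is a function $\Xi(t,s)$, Lipschitz uniformly in the perturbation, with $\frac12B(t,s)\le|\Xi|\le2B(t,s)$ and*

$$\big|\Delta A(t,s)-\Delta A(t,s')-\Xi(t,s)\big(\Delta A_0(s)-\Delta A_0(s')\big)\big|\lesssim c\,B(t,s)\,|s-s'|^{1/2}\big(H(s)+H(s')\big).$$

*Proof.* We make the bootstrap assumptions

$$\tfrac12\le\tilde P/P\le2,\qquad \tilde h\ge\tfrac14\inf h,\qquad |\Delta A|\le C_*+1,$$

$$|\Delta A(t,s)-\Delta A(t,s')|\le4B(t,s)\,|s-s'|^{1/2}\big(H(s)+H(s')\big).\tag{3.9}$$

The best constant in (3.9) is continuous in $t$, since $\Delta A$ is Lipschitz and $H\ge\tau$. While the assumptions hold, Lemma 3.1 and Theorem 1.3 continue the solution. So it suffices to improve them.

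We fix a small $\eta\le\gamma/11$, depending on the unperturbed solution and on $c,\tau$. Below, $C$ may depend on all of these, but not on the perturbation.

**Step 1: the inner region.** Let $t_*\in[-2\eta,T+\eta]$. Consider the region $\mathcal U$ with $v_1=t_*+5\eta$ and $|t-t_*|\le2\eta$, restricted to the bootstrap interval. For small $\eta$, $B$ is nearly constant there. Since $A$ is Lipschitz and $H\ge\tau$, (3.9) shows that $C_0B(t_*)H$ controls $\tilde A$. So Lemma 3.4 applies, with

$$E\lesssim\int_{t_*-9\eta}^{t_*+5\eta}B^2H^2\le c.\tag{3.10}$$

Put $j(t)=B(t)H(t)$. For $\rho\le\eta$ we obtain $\tilde h\ge\frac12$, $|\tilde K|\lesssim j^2$ and $(|\tilde A-\tilde\Phi|^2)_J\lesssim\rho j^2$.

**Step 2: closeness in a weak norm.** Put

$$X(t)=\|\Delta A\|_{L^2}+\|\Delta P\|_{L^1},\qquad \mathcal L(X)=X\log(2+1/X).$$

By (2.8), $|\Delta x|+|\Delta\psi|\le CX$ and $|\Delta Q|\le C\rho X$. Because $A$ is Lipschitz, replacing $P$ by $\tilde P$ changes its weighted mean over any interval by at most $CX$. Hence

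$$|\Delta\hat a|\le C'\mathcal M(\Delta A)+CX,\qquad \|\Delta\hat a\|_{L^2}\le CX.$$

Here $\mathcal M$ is the uncentered maximal operator, and $C'$ depends only on the bounds for $P$.

Subtract the two equations for $m$ in (2.8). The term $\tilde\sigma\tilde\Upsilon\Delta m$ has a good sign, and the unperturbed solution has $\hat a=O(\rho)$ and $m=O(\rho^3)$. By Cauchy–Schwarz and Step 1,

$$|\Delta m|\le CX\big(\|\tilde A-\tilde\Phi\|_{L^2(J)}+\rho^{3/2}\big)\le CX\min\big(1,(1+j)\rho\big).$$

At $t=0$, this and Step 1 give $\tilde h>\frac14\inf h$ for small $X(0)$, so $\tilde A_0\in\mathfrak D$. In general we obtain

$$|\Delta w|\le C(1+j^2)\min(1,X/\rho),\qquad |\Delta(Z\psi)|+|\Delta V|\le C(1+j^2)\mathcal L(X).$$

Using $\hat a=O(\rho)$ once more, (2.7) yields

$$
\begin{aligned}
|\partial_t\Delta\log P|&\le C(1+j^2)\min(1,X/\rho)+C|\Delta P^*|,\\
\partial_t|\Delta A|&\le|\tilde K||\Delta\hat a|+C(1+j^2)\mathcal L(X)+C|\Delta P^*|.
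\end{aligned}\tag{3.11}
$$

Along a ray, the label $2t-s$ moves with speed two. So the first line gives, for every $s$,

$$\int_0^t|\Delta P^*|\,dt'\le C\Big\|\sup_{t'\le t}|\Delta P|\Big\|_{L^1}\le C\int_0^t(1+j^2)\mathcal L(X)\,dt'.$$

Combining this with the second line,

$$X(t)\le X(0)+C\int_0^t(1+j^2)\mathcal L(X)\,dt'.$$

Since $\int j^2\le c$, Osgood's lemma gives $X=o(1)$.

This proves (ii) and improves the assumption on $\tilde h$. It also gives $|\Delta\log P|\lesssim c$, provided $\eta$ is so small that $\int_{\{\rho\le\eta\}}|K|\,dt\le c$ on every ray. Moreover,

$$\int\sup_s|\tilde K|\,dt\le C_0c+2\int\sup_s|K|\,dt+o(1).$$

Grönwall's inequality in $L^\infty$, applied to the second line of (3.11), now gives (i), with $C_*$ independent of $\eta,\gamma,c,\tau$. This fixes the choice of $C_*$ in the bootstrap.

**Step 3: proof of (iii).** Let $\xi(\rho)$ be a Lipschitz cutoff with values in $[0,1]$, equal to $1$ for $\rho\le\eta/2$ and to $0$ for $\rho\ge\eta$. Put

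$$\Xi=\exp\int_0^t\big((1-\xi)\tilde K-i\tilde V\big)dt'.$$

By Lemma 2.2(a) and (2.9), $\Xi$ is uniformly Lipschitz. By (ii) and the choice of $\eta$, we have $\frac12B\le|\Xi|\le2B$. Equation (2.7) gives $\tilde A=\Xi\,(\tilde A_0+\mathcal J+\mathcal G)$, where

$$\mathcal J=\int_0^t\frac{\xi}{\Xi}\tilde K(\tilde A-\tilde\Phi)\,dt',\qquad \mathcal G=\int_0^t\frac{\tilde R-(1-\xi)\tilde K\tilde\Phi}{\Xi}\,dt'.$$

The function $\mathcal G$ is uniformly Lipschitz for the same reason, and $\mathcal J$ is bounded.

Let $s'=s+\ell$ with $0<\ell\le\eta$. Only times within $2\eta$ of the passages $t_*\in s+\pi\mathbb Z$ contribute to $\mathcal J(t,s)$ or $\mathcal J(t,s')$. At each passage we apply (3.7) with $\chi=\xi/\Xi$. The factor $\sup|\chi|\lesssim1/B(t_*)$ cancels the factor $B(t_*)$ in the weight. The intervals in (3.10) are disjoint, so the values of $E$ sum to at most $C_0c$. Hence the left side of (iii) is at most

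$$C_0c\,B(t,s)\,\ell^{1/2}\big(H(s)+H(s')\big)+C\ell.$$

Since $H\ge\tau$, this proves (iii) for $\ell\le\ell_1$, with $\ell_1>0$ independent of the perturbation.

For $\ell\ge\ell_1$, average (3.9) over an interval of length $\ell_0$ containing $s$. This gives

$$|\Delta A(t,s)|\le C\ell_0^{1/2}H(s)+\ell_0^{-1/2}X,$$

and the same bound holds for $\Delta A_0$. Taking first $\ell_0$ and then $X$ small proves (iii) in this range too.

For small $c_0$, (iii) improves (3.9), and the bootstrap closes. ∎

**Corollary 3.6.** *The set of data that are untrapped up to time $T$ is open. As $\|\Delta A_0\|\to0$, the differences $\Delta A$ and $\Delta P$ tend to zero uniformly on $\{t\le T\}$, and so does $\Delta h$ away from $\Gamma$. Also, $\Delta A(t,\cdot)$ is controlled by an admissible weight tending to zero in $L^2$.*

*Proof.* The unperturbed solution is untrapped slightly beyond $T$. Add $\tau$ to the weight of Lemma 3.3(b), and apply Proposition 3.5, taking $c$ and then $\tau$ arbitrarily small. ∎

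**Pulses.** Fix a smooth odd function $f$ supported in $[-1,1]$, with $0\le f\le1$ on $[0,1]$ and $f=1$ on $[\frac14,\frac12]$. For $s_0\in(0,\pi)$ and small $\delta$, put

$$f_\delta(s)=f\Big(\frac{s-s_0}\delta\Big),\qquad H_\delta(s)=\delta^{1/8}\big(\delta+\mathrm{dist}(s,s_0)\big)^{-5/8}.$$

Then $\|f_\delta\|+\|f_\delta\|_{BV}\lesssim1$ and $\|f_\delta\|_{L^2}\to0$. The weight $H_\delta$ is admissible, because $\frac58\cdot\frac32<1$, and $C_0H_\delta$ controls $f_\delta$. Also $\int H_\delta^2\lesssim1$, and $H_\delta^2$ concentrates at $s_0$.

Write $t_k=s_0+k\pi$ and $B_k=B(t_k)$. We will apply Proposition 3.5 with $\Delta A_0=\varepsilon f_\delta$ and $H=C_0\varepsilon H_\delta+\tau$. Its hypotheses hold for small $\tau$ and then small $\delta$, provided that

$$\varepsilon\le1,\qquad C_0\,\varepsilon^2\sum_{-\gamma\le t_k\le T+\gamma}B_k^2\le c.\tag{3.12}$$

Suppose in addition that $B(t,\cdot)$ is within a factor two of $B_k$ on an interval $I\ni s_0$. Then (iii) gives

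$$
\begin{gathered}
\tilde A(t,\cdot)=\varepsilon\,\Xi(t,s_0)f_\delta+\mathcal R,\\
\mathcal R\text{ is controlled on }I\text{ by }\ C_0cB_k(\varepsilon H_\delta+\tau)+\mathrm{Lip}(A)|I|^{1/2}+o(1).
\end{gathered}\tag{3.13}
$$

Here we take $s$ in (iii) to be the point nearer to $s_0$, and use $|\Xi(t,s)-\Xi(t,s_0)|\le C\delta$ on the support of $f_\delta$.

### 3.6. Estimates for the blueshift

For data untrapped up to time $N\pi$ and $s\in(0,\pi)$, define

$$S(s)=\sum_{n=0}^{N-1}B(s+n\pi)^2.$$

**Lemma 3.7.** *There is $s\in(0,\pi)$ with $S(s)\ge N$.*

*Proof.* We use the timelike Bonnet–Myers theorem in the form proved in [5]. Consider a globally hyperbolic four-dimensional spacetime with a $C^1$ metric, satisfying $\mathrm{Ric}(X,X)\ge-3g(X,X)$ in distributions for timelike $X$. The theorem states that every timelike curve in it has length at most $\pi$.

For unit timelike $X$, (1.1) gives $\mathrm{Ric}(X,X)\ge3+2|\phi|^2+2|D_X\phi|^2\ge3$, since the Maxwell field contributes a nonnegative term.

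To check the regularity, reparametrize $u$ and $v$ by proper time on $\Gamma$. Then (2.1) and (2.2) give

$$\log2\kappa=\int_u^v\sigma|b|^2q\,du',\qquad \log2q=\int_u^vwp\,dv'.$$

By (2.1)–(2.5), $\partial_v(\sigma|b|^2q)$ and $\partial_u(wp)$ are locally bounded, and continuous off $\Gamma$. Hence $2\kappa,2q,h,2p$, and with them $\Omega$ and $r/\rho$, are $C^1$ functions equal to $1+O(\rho^2)$, with gradient $O(\rho)$. So $g$ is $C^1$ in the associated Cartesian coordinates. Since the Christoffel symbols are bounded, the Einstein equations hold in distributions across $\Gamma$.

Apply the theorem to the open diamond between the center points at times $n\pi$ and $(n+1)\pi$. Proper time on $\Gamma$ is $dt/B$, so

$$\int_{n\pi}^{(n+1)\pi}\frac{dt}B\le\pi .$$

Jensen's inequality gives $\int_{n\pi}^{(n+1)\pi}B^2dt\ge\pi$. Summing over $n$ gives $\int_0^\pi S\ge N\pi$. ∎

**Lemma 3.8.** *There are universal $c_1,c_2\in(0,1)$ with the following property. Let $A_0$ be untrapped up to time $N\pi$, with $S=S(s_0)\ge1$, and put $\varepsilon=(c_1/S)^{1/2}$. For small $\delta$, the datum $A_0+\varepsilon f_\delta$ is untrapped up to time $N\pi$, and*

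$$\tilde S(s_0+2\delta)\ge(1+c_2)S.$$

*Proof.* Take $T=N\pi$ and a small $\gamma<\min(s_0,\pi-s_0)$. Then (3.12) holds with $c=C_0c_1$. We follow the ray $s_1=s_0+2\delta$, and fix a small $\rho_0$. The constants $C$ below are independent of $\rho_0$ and $\delta$.

By (2.2), the change of $\log\tilde B$ during one passage through $\{\rho\le\rho_0\}$ is

$$\int_{\rm in}\tilde\sigma|\tilde b|^2d\tilde x-\int_{\rm out}\tilde\sigma|\tilde a|^2d\tilde x+\log\tilde h_{\rm entry}-\log\tilde h_{\rm exit}.$$

By (ii), the last two terms are $O(\rho_0^2)+o(1)$. The corresponding change of $\log B$ is $O(\rho_0^2)$. Outside $\{\rho\le\rho_0\}$, the changes of $\log\tilde B$ and $\log B$ differ by $o(1)$. In both integrals, $\tilde\sigma\,d\tilde x\approx d\rho/\rho$.

*The loss.* On the outgoing part of the $k$-th passage, the interval $J=[s_1,s_1+2\rho]$ misses the support of $f_\delta$. By (3.13) and Lemma 3.3(a),

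$$|\tilde a|\lesssim\rho^{1/2}\big(c\,\varepsilon B_kH_\delta(s_1+2\rho)+C\big).$$

So the outgoing integral is $\lesssim c^2\varepsilon^2B_k^2+C\rho_0$.

*The gain.* On the incoming part, $J=[s_1-2\rho,s_1]$, and $\tilde b$ is the value of $\tilde A-\tilde\Phi$ at the left endpoint. Let $\frac34\delta\le\rho\le\frac78\delta$. Then $f_\delta=1$ at that endpoint, $0\le f_\delta\le1$ on $J$, and $f_\delta=0$ on more than half of $J$. Hence $1-\langle f_\delta\rangle\gtrsim1$. The remainder in (3.13) contributes at most $C_0c\,\varepsilon B_k+o(1)$ to $\tilde b$. For small $c_1$ we get $|\tilde b|\gtrsim\varepsilon B_k$, so the incoming integral is $\gtrsim\varepsilon^2B_k^2$.

For small $c_1$, the gain dominates the loss. At time $s_1+n\pi$ the ray has completed the incoming parts with $k\le n$ and the outgoing parts with $k<n$. Taking $\rho_0$ and then $\delta$ small, we obtain a universal $c_3>0$ with

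$$\log\frac{\tilde B(s_1+n\pi)}{B_n}\ge c_3\varepsilon^2\sum_{k\le n}B_k^2\qquad(0\le n<N).$$

Therefore

$$\tilde S(s_1)\ge S+2c_3\varepsilon^2\sum_{k\le n<N}B_k^2B_n^2\ge S+c_3\varepsilon^2S^2=(1+c_1c_3)S.\qquad∎$$

### 3.7. A trapped surface formation criterion

**Proposition 3.9.** *There are universal constants $L_1,L_2$ with the following property. Let $A_0$ be untrapped up to time $t_n=s_0+n\pi$, where $s_0\in(0,\pi)$, and suppose that*

$$B_n^2\ge L_2\Big(1+\sum_{0\le k<n}B_k^2\Big).\tag{3.14}$$

*Then $A_0+(L_1/B_n)f_\delta\in\mathfrak C$ for small $\delta$, and a trapped sphere forms in $\{t<t_n\}$.*

*Proof.* We choose universal constants in this order: $c_4$ small, $L$ large, $L_1$ large, $L_2$ large. We then choose $\gamma$ small in terms of the unperturbed solution, then $\tau\le1/B_n$, and finally $\delta$. Constants $C$ do not depend on $\gamma,\tau,\delta$. Put

$$\varepsilon=\frac{L_1}{B_n},\quad c=\frac{c_4}{L_1},\quad T=t_n-2\gamma,\quad v_1=t_n-\delta,\quad v_2=t_n+\delta,\quad P_n=\frac1{2B_n}.$$

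Since $t_n>T+\gamma$, condition (3.12) follows from (3.14). So the perturbed solution is untrapped up to time $T$. From now on we drop the tildes.

For $T-\delta\le t\le T$ and labels in $[t_n-5\gamma,t_n+\gamma]$, we have $|A|\le C$ and $P_n/2\le P\le2P_n$. By (3.13),

$$A=\lambda(t)f_\delta+\mathcal R,\qquad |\lambda|\approx L_1,\qquad \mathcal R\text{ is controlled by }H^\flat=C_0c_4H_\delta+1.\tag{3.15}$$

**Step 1: the region in front of the pulse.** Consider the triangle $\{t\ge T-\delta,\ v\le v_1\}$. On its base $f_\delta=0$, and $E=\int(H^\flat)^2\lesssim c_4^2+\gamma$.

We assume as a bootstrap that $P_n/4\le P\le4P_n$, that $|A|\le2C$, and that $4H^\flat$ controls $A$. By (3.6), $\int|K|\,dt\lesssim E$. This improves the first two assumptions. With $\Theta=\int_{T-\delta}^tV\,dt'$, we have

$$e^{i\Theta}A=A(T-\delta,\cdot)+\int e^{i\Theta}K\hat a\,dt'+\int e^{i\Theta}R\,dt'.$$

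By (3.7), (2.9) and Lemma 2.2, $A$ is controlled by $(1+C_0E)H^\flat+C\gamma^{1/2}\le2H^\flat$. This improves the third assumption. By Lemma 3.1 and Theorem 1.3, the whole triangle lies in the development.

On $v=v_1$, writing $\rho_1=(v_1-u)/2$, we obtain

$$
\begin{gathered}
q\approx P_n,\qquad x\approx P_n\rho_1,\qquad |\zeta|\lesssim P_n\rho_1^{1/2}H^\flat(u),\\
|\phi|\le C,\qquad |Q|\le Cx^2,\qquad m\ge-Cx^3.
\end{gathered}\tag{3.16}
$$

**Step 2: the pulse.** Put $u_0=2T-v_2$ and $u_1=v_1-2L\delta$, and consider the rectangle $[u_0,u_1]\times[v_1,v_2]$. Its edge $u=u_0$ lies in $\{T-\delta\le t\le T\}$.

Summing (3.15) over dyadic distances from $s_0$ shows that $\mathcal R$ has oscillation $\lesssim1$. So $|a-\lambda f_\delta|\lesssim1$ on this edge. By (ii), $h\approx1$ there. Consequently, for some universal $c_5>0$, on $u=u_0$ we have

$$\kappa\lesssim P_n,\qquad |\theta|\le c_5^{-1}L_1P_n,\qquad |\theta|\ge2c_5L_1P_n\ \text{ where }f_\delta=1.\tag{3.17}$$

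In the rectangle we assume as a bootstrap that $|\theta|\le2c_5^{-1}L_1P_n$ and $|h|\le2$. Since $\partial_u\kappa\le0$, we have $\kappa,|p|\lesssim P_n$. For large $L$ it follows that $x\approx P_n\rho_1$.

Integrating from $v_1$ gives $|\phi|\le C$, $|Q|+|U|\le Cx^2$ and $m\ge-Cx^3$. In particular $h\le\frac32$ and $|W|\lesssim1/x$, so (2.1) gives $q\approx P_n$. Now (2.5) gives

$$|D_v\zeta|\lesssim|\theta|/\rho_1+C\rho_1,\qquad |D_u\theta|\lesssim|\zeta|/\rho_1+C\rho_1.$$

By (3.16), the total change of $|\theta|$ along an incoming ray is

$$\lesssim P_n\int_{L\delta}^{2\gamma}\Big(\frac{H^\flat(v_1-2\rho_1)}{\rho_1^{1/2}}+\frac{L_1\delta}{\rho_1^2}\Big)d\rho_1+C\gamma^2\lesssim P_n\Big(1+\frac{L_1}L\Big).\tag{3.18}$$

For large $L$ and $L_1$, this change is less than $c_5L_1P_n$. So the assumption on $\theta$ improves, and $|\theta|\ge c_5L_1P_n$ wherever $f_\delta=1$.

By (2.2), $\log\kappa$ is bounded. Proposition 2.1 therefore continues the solution through the rectangle, unless $h$ reaches $-2$. If the solution reaches $(u_1,v_2)$, then at that point (2.3) gives

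$$m\gtrsim L_1^2P_n\delta,\qquad\text{while}\qquad x\approx LP_n\delta.$$

For large $L_1$ this forces $h<0$. In either case there is a trapped sphere.

**Step 3: openness.** Fix $\delta$, and apply Corollary 3.6 around $A_0+\varepsilon f_\delta$. For all sufficiently close data, the bounds on $A$ and $P$ and the bounds (3.17) persist, with slightly worse constants. The weight $H^\flat$ acquires an admissible summand of arbitrarily small $L^2$ norm.

This changes $E$ arbitrarily little. It also changes the integral in (3.18) arbitrarily little, because $\rho_1\ge L\delta$ there. Steps 1 and 2 therefore apply to a whole neighborhood of $A_0+\varepsilon f_\delta$. ∎

### 3.8. The proofs of Theorems 1.2 and 1.1

*Proof of Theorem 1.2.* Start from the ray given by Lemma 3.7, and apply Lemma 3.8 repeatedly. This produces data $A_0^{(i)}$, all untrapped up to time $N\pi$, and rays $s^{(i)}\in(0,\pi)$ with

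$$S^{(i)}(s^{(i)})\ge N(1+c_2)^i.$$

Each difference $A_0^{(i)}-A_0$ is a finite sum of smooth pulses. Their amplitudes sum to at most

$$\sum_{i\ge0}\Big(\frac{c_1}{N(1+c_2)^i}\Big)^{1/2}\lesssim N^{-1/2}.$$

Let $n<N$ be the smallest index for which $B^{(i)}(s^{(i)}+n\pi)$ is unbounded in $i$. Along a subsequence, (3.14) holds and $B_n\to\infty$. Choose a member of this subsequence with $L_1/B_n\le N^{-1/2}$, and apply Proposition 3.9. ∎

*Proof of Theorem 1.1.* Suppose that $A_0$ forms no black hole. Then every outgoing cone of its development reaches $\mathcal I$. So the development is $\{u<T\}$ for some $T\in(0,\infty]$, and $h>0$ everywhere.

If $T=\infty$, Theorem 1.2 applies for every $N$. Hence $A_0\in\overline{\mathfrak C}$.

If $T<\infty$, Theorem 1.3 gives times $t\uparrow T$, which we may take outside $\pi\mathbb Z$, along which $B(t)\to\infty$. The values $B(t-k\pi)$ with $k\ge1$ stay bounded. So Proposition 3.9 applies with amplitudes tending to zero, and again $A_0\in\overline{\mathfrak C}$.

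The outgoing cone through a trapped sphere does not reach $\mathcal I$, so every datum in $\mathfrak C$ forms a black hole. Thus every datum without a black hole lies in $\partial\mathfrak C$. Being the boundary of an open set, $\partial\mathfrak C$ is closed and nowhere dense.

Hence $\mathfrak D\setminus\partial\mathfrak C$ is open and dense, and all of its elements form black holes. By Corollary 3.2, they have complete $\mathcal I$. ∎

## 4. Appendix

### 4.1. Proof of Proposition 2.1

Away from $\Gamma\cup\mathcal I$, use the gauge $\mathcal A_v=0$. The $u$-equations for $\kappa,\theta$ and the $v$-equations for $x,\phi,m,Q,q,\zeta,\mathcal A_u$ form a semilinear first-order system. Its coefficients are smooth where $\kappa,q>0$ and $0<x<\pi/2$, whatever the sign of $h$. Local existence, uniqueness and criterion 1 follow by integration along characteristics.

To include the ends, write the equations as

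$$
\begin{gathered}
\partial_t^2x-\partial_\rho^2x=-4wpq,\qquad \partial_t\psi=\Pi-iV\psi,\\
\partial_t\Pi-\partial_\rho^2\psi=-iV\Pi+4pq\,(\psi\,\mathrm{Re}Z-w\Phi),
\end{gathered}
$$

with $Q,m,V$ defined by (2.8). Take $(x-\rho,\psi)\in W^{2,\infty}$ and $(\partial_tx,\Pi)\in W^{1,\infty}$, all vanishing at both ends, with $p,q,h>0$.

Then $\Phi,a,b$ are Lipschitz, and $a=b=0$ on $\Gamma$. So $m/\rho^3$, $Q/\rho^3$, $\partial_\rho m/\rho^2$ and $\partial_\rho Q/\rho^2$ are bounded. It follows that $w,Z\in W^{1,\infty}$ and $V\in W^{2,\infty}$, and that $w$ vanishes at both ends. Each of these operations is locally Lipschitz in the stated norms.

The nonlinearity is thus a locally Lipschitz map of this space into itself. By odd reflection, d'Alembert's formula is bounded on the same space. Picard iteration gives a unique solution, for a time depending only on these norms and on lower bounds for $p,q,h$.

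The same argument applies in the domain of dependence of an interval containing just one end. If that end is $\mathcal I$, we integrate (2.8) from $\mathcal I$, with constant boundary values.

It remains to recover the time components of (2.3) and (2.4). The one for $Q$ follows from

$$\partial_t\mathrm{Im}(\bar\psi\Pi)=\partial_\rho\mathrm{Im}(\bar\psi\partial_\rho\psi).$$

For $m$, let $n$ be $\partial_tm$ minus the value prescribed by (2.3). Cross-differentiation gives $\partial_\rho n=-\sigma\Upsilon n$. Since $n$ vanishes at the end from which we integrated, $n=0$. Equations (2.2) then follow from (2.1) and (2.3). By local uniqueness, the union of all developments is the maximal one.

Finally, assume the bounds in criterion 2. If $z\in\Gamma$, they give $m=O(\rho^3)$. As in Lemma 2.2, the functions $K$, $\mathfrak dK$, $\mathfrak d(K\Phi)$, $\mathfrak dR$ and $\partial_sV$ are bounded. By (2.7) and (2.9), $A$ and $P$ are uniformly Lipschitz in the past of $z$, near $z$.

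Let $t_0$ be earlier than the time of $z$. By continuity, the assumed bounds hold, with doubled constants, in a slightly wider cone up to time $t_0$. So the Lipschitz bounds hold on a slightly larger interval of $\{t=t_0\}$, with constants independent of $t_0$. If $t_0$ is close to the time of $z$, the local solution from this interval contains a neighborhood of $z$. ∎

### 4.2. Proof of Lemma 3.3

(a) Averaging the defining inequality over $s'$ gives the first bound.

If $I''\subset I'\subset I$ and $|I''|\ge|I'|/2$, then

$$|f_{I''}-f_{I'}|\lesssim|I'|^{1/2}H_{I'}\le\|H\|_{L^2(I)}.$$

Applying this along a chain from an interval of length $\ell$ containing $s$ up to $I$ gives the third bound.

For the second bound, put $H_*=\inf_IH$, and let $I'$ range over the dyadic subintervals of $I$ of generation $k$. Admissibility gives $H_{I'}\lesssim2^{2k/3}H_*$, and the average of $(H_{I'})^{3/2}$ is $\lesssim H_*^{3/2}$. So the average of $(H_{I'})^2$ is $\lesssim2^{k/3}H_*^2$. The $k$-th martingale difference of $f$ therefore has mean square $\lesssim2^{-2k/3}|I|H_*^2$. Summing over $k$ gives the bound.

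(b) Put

$$F_0(s)^2=\int_{\mathbb T}\frac{|f(s)-f(s')|^2}{\mathrm{dist}(s,s')^2}\,ds'.$$

Then $\|F_0\|_{L^2}\approx\|f\|_{\dot H^{1/2}}$. By Cauchy–Schwarz, $|f(s)-f_I|\le|I|^{1/2}F_0(s)$ for $s\in I$, so $F_0$ controls $f$.

We now use the iteration of Rubio de Francia [22]. Let $M_0$ be the norm of $\mathcal M$ on $L^{4/3}(\mathbb T)$, and define

$$H^{3/2}=\sum_{k\ge0}(2M_0)^{-k}\mathcal M^k\big(F_0^{3/2}\big).$$

Then $H\ge F_0$, $\|H\|_{L^2}\lesssim\|F_0\|_{L^2}$, and $\mathcal M(H^{3/2})\le2M_0H^{3/2}$. So $H$ is admissible. ∎
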